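\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cq}{\hfill$\square$\medskip}
\newcommand{\proof}{\noindent{\bf Proof:} }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{\bf HIGHWAYS AND HUBS IN RANDOM PLANAR MAPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study all geodesics of a random planar map with $n$ edges simultaneously. We prove that, with high probability, its highway dimension is at most a power of $\log n$: For every $r$, the geodesics of length $r$ that lie in a given ball of radius $4r$ can all be hit by $O(\log^{14}n)$ vertices. We also show that the optimal average size of a hub labeling is of order exactly $\log n$. In particular, distances can be recovered from labels of $O(\log^2n\,\log\log n)$ bits, whereas planar graphs require $n^{1/3}$ bits in the worst case. The results hold for regular critical Boltzmann maps, including uniform maps, triangulations and quadrangulations. The upper bounds extend to maximal planar graphs.
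\end{abstract}

\section{Introduction}

The purpose of this paper is to show that the long geodesics of a large random planar map are carried by a very small number of routes. This answers, for generic planar networks, two questions that arise in the theory of shortest path algorithms.

The first question concerns the {\it highway dimension} of Abraham, Fiat, Goldberg and Werneck \cite{AFGW}. This is the least integer $h$ such that, for every $r>0$ and every ball of radius $4r$, some set of $h$ vertices meets all geodesics of length greater than $r$ contained in the ball. Several algorithms used on road networks are provably efficient when $h$ is polylogarithmic in the size $n$ of the graph \cite{ADFGW}. Planarity does not ensure this, since $h$ is of order $\sqrt n$ for a square grid. A model designed to have small highway dimension is proposed in \cite{AFGW}, and related continuous models have been constructed by Aldous \cite{Al}, Kendall \cite{Ke} and Kahn \cite{Ka}. In each of them a hierarchy of fast roads is part of the definition. One may ask whether such a hierarchy appears by itself in a uniformly chosen planar network whose edges all have length one.

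The second question concerns {\it distance labels}. Each vertex receives a binary string, and the distance between two vertices must be computable from their two strings alone. Gavoille, Peleg, P\'erennes and Raz \cite{GPPR} showed that the optimal length is of order $\log^2n$ for trees, and at least of order $n^{1/3}$ for planar graphs. The latter bound has very recently been matched up to logarithmic factors, see Alstrup and Jensen \cite{AJ}. Most constructions use {\it hub labelings} \cite{CHKZ}, where each vertex stores its distances to a few other vertices, its hubs, and any two vertices have a common hub on a geodesic between them. A random planar map has diameter $n^{1/4+o(1)}$ \cite{CS,CFGN}, hence treewidth at most $n^{1/4+o(1)}$, and the separator method of \cite{GPPR} then gives labels of that length. We are not aware of any better bound for random maps.

We prove that both quantities are polylogarithmic. With high probability, a uniform planar map with $n$ edges has highway dimension $O(\log^{14}n)$, and at most $O(nr^{-3}\log^9n)$ of its vertices are midpoints of geodesics of length $2r$ (Theorem \ref{highway}). The least possible average number of hubs per vertex is of order $\log n$ (Theorem \ref{hubs}).

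The closest earlier results deal with the Brownian map, which is the scaling limit of our models \cite{LG3,Mi2}. Le Gall \cite{LG2} discovered that geodesics towards a typical point of this space merge. Miller and Qian \cite{MQ} established a strong form of confluence for all geodesics, and proved the conjecture of \cite{AKM} that the union of their interiors has dimension one. Theorem \ref{highway} is a discrete counterpart of this statement. It cannot be deduced from the scaling limit, which does not distinguish paths sharing a vertex from paths at distance $o(n^{1/4})$, and says nothing about small scales. In the discrete setting, Bouttier and Guitter \cite{BG1} computed mean values of several statistics of geodesics in quadrangulations. Here we need bounds for all pairs of vertices and all scales together. The Brownian map plays no role in our proofs.

Let us describe the contents of the paper. The assumptions and the main theorems are stated in Section 2. In Section 3 we select one geodesic for each ordered pair of vertices, and we code the map seen from one vertex by a spatial tree whose positions are positive. Section 4 contains exponential moment estimates for such trees. The main point is that each large oscillation of the positions gives the tree a chance to reach the negative half-line, so that a positive tree has few oscillations. These estimates survive a union bound over all vertices and all choices of the root. They yield the geometric properties listed in Section 5, where a surgery argument also bounds the size of the union of all geodesics between two vertices. Section 6 derives the theorems from these properties. For Theorem \ref{highway}, we use re-rooting to show that a vertex in the middle of one long geodesic lies on geodesics between many pairs, and then count pairs. For Theorem \ref{hubs}, we choose hubs by the random rule of Kosowski and Viennot \cite{KV}. Section 7 treats maximal planar graphs.

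\section{Assumptions and statement of the main results}

Maps are finite, planar and rooted at an oriented edge. Loops and multiple edges are allowed. The {\it root face} $f_0$ lies to the left of the root edge. We write $V$ for the vertex set of a map $m$, $d$ for the graph distance, and
$$B(x,r)=\{v\in V:d(x,v)\le r\},\qquad I(x,y)=\{v\in V:d(x,v)+d(v,y)=d(x,y)\}.$$

Let $q=(q_k)_{k\ge1}$ be nonnegative numbers, with $q_k>0$ for some $k\ge3$. The weight of $m$ is $\mu(m)=\prod_f q_{\deg f}$, where $f$ runs over the faces. For $\alpha\in\{-1,0\}$, set
$$F_\alpha(R,S)=\sum_{k\ge1}q_k\,[z^\alpha]\,(z+S+R/z)^{k-1}.$$
We assume that there exist $R>1$ and $S\ge0$ such that:
\begin{itemize}
\item $R=1+F_{-1}(R,S)$ and $S=F_0(R,S)$.
\item The Jacobian matrix of $(F_{-1},F_0)$ at $(R,S)$ has spectral radius $1$.
\item $\sum_k q_kt^k<\infty$ for some $t>S+2\sqrt R$.
\end{itemize}
This is the usual notion of a regular critical weight sequence \cite{Mi1}. If $S=0$, then $q_k=0$ for odd $k$, and maps of positive weight are bipartite.

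Let $Z_n$ be the total weight of the maps with $n$ edges. When $Z_n>0$, let ${\bf m}_n$ be a random map with $n$ edges and law $\mu/Z_n$. The following choices satisfy our assumptions, and make ${\bf m}_n$ uniform over the indicated class (unlisted weights vanish).
\begin{center}
\begin{tabular}{llll}
all maps & $q_k=12^{-k/2}$ & $R=4/3$ & $S=3^{-1/2}$\\
bipartite maps & $q_{2k}=8^{-k}$ & $R=3/2$ & $S=0$\\
quadrangulations & $q_4=1/12$ & $R=2$ & $S=0$\\
triangulations & $q_3=432^{-1/4}$ & $R=\sqrt3$ & $S=3^{1/4}(\sqrt3-1)$
\end{tabular}
\end{center}
In these cases, the classical enumeration formulas show that $Z_n$ is of order $n^{-5/2}$ whenever it is nonzero (see \cite{Tu2} and \cite{CLG}).

For an integer $r\ge1$, let $W_r$ be the set of all midpoints of geodesics of length $2r$.

\begin{theorem}\label{highway}
Let $p>0$. There is a constant $C$ such that, for $n$ large, the following holds for all maps with $n$ edges outside a set of weight at most $n^{-p}$, and for every integer $r\ge1$.
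\begin{description}
\item{\rm(i)} $|W_r|\le C\,n\,r^{-3}\log^9n$.
\item{\rm(ii)} There is a set $H_r\subset V$ that meets every geodesic of length $r$ and satisfies
$$|H_r\cap B(x,Kr)|\le CK^4\log^{14}n\qquad\hbox{for all }x\in V,\ K\ge1.$$
\end{description}
\end{theorem}

A {\it hub labeling} is a family $(\cL(x))_{x\in V}$ of subsets of $V$ such that $\cL(x)\cap\cL(y)\cap I(x,y)\ne\varnothing$ for all $x,y\in V$.

\begin{theorem}\label{hubs}
Let $p>0$. There is a constant $C$ such that, for $n$ large, the following holds for all maps with $n$ edges outside a set of weight at most $n^{-p}$.
\begin{description}
\item{\rm(i)} For every nonempty $U\subset V$, there is a hub labeling such that
$$\frac1{|U|}\sum_{x\in U}|\cL(x)|\le C\log n,\qquad \max_{x\in V}|\cL(x)|\le C\log n\,\log\log n.$$
\item{\rm(ii)} Every hub labeling satisfies $\displaystyle\frac1{|V|}\sum_{x\in V}|\cL(x)|\ge C^{-1}\log n$.
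\end{description}
\end{theorem}

\begin{corollary}\label{coro}
Let $n\to\infty$ along a sequence on which $Z_n$ is bounded below by a power of $n$, as in the four examples above. For every $p>0$, with probability at least $1-n^{-p}$:
\begin{description}
\item{\rm(i)} The highway dimension of ${\bf m}_n$ is $O(\log^{14}n)$.
\item{\rm(ii)} ${\bf m}_n$ has distance labels of average length $O(\log^2n)$ and maximal length $O(\log^2n\,\log\log n)$, with a decoder that does not depend on the map.
\item{\rm(iii)} The graph distance of ${\bf m}_n$ is the minimum of the distances in $O(\log^{15}n)$ spanning trees.
\end{description}
\end{corollary}

\noindent{\bf Remark.} It is common to perturb edge lengths so that geodesics become unique, and to hit only those that remain. The set $H_r$ meets all geodesics, so that Theorem \ref{highway} holds for any way of breaking ties.

\medskip
In what follows, $c$ and $C$ are positive constants that depend only on $q$ and $p$ and may change from line to line.

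\section{Coding extremal geodesics by spatial trees}

We first break ties by a rule taken from Erickson, Fox and Lkhamsuren \cite{EFL}. In the dual graph of $m$, send one unit of flow from each face to $f_0$, in any way. Let $\omega(e)$ be the net flow across the oriented edge $e$ from left to right, and extend $\omega$ additively to paths. If $\Gamma$ is an oriented simple cycle, then $|\omega(\Gamma)|$ is the number of faces that $\Gamma$ separates from $f_0$, and
\begin{equation}\label{sign}
\omega(\Gamma)<0\ \hbox{ if $f_0$ is to the left of $\Gamma$},\qquad \omega(\Gamma)>0\ \hbox{ otherwise.}
\end{equation}

\begin{lemma}\label{extremal}
Among all geodesics from $x$ to $y$, a unique one $P(x,y)$ minimizes $\omega$. Its subpath from $x'$ to $y'$ is $P(x',y')$. If some geodesic from $x$ to $y$ traverses the root edge in its own direction, then so does $P(x,y)$.
\end{lemma}

\proof Two geodesics from $x$ to $y$ visit their common vertices at the same times. They thus differ along a succession of lenses, each made of two subpaths that form a simple cycle. Exchanging the two sides of a lens produces another geodesic, and changes $\omega$ by (\ref{sign}). This gives uniqueness, and the assertion about subpaths follows. Suppose that a geodesic $\gamma$ traverses the root edge and $P(x,y)$ does not. The root edge then lies on a lens, which we orient in agreement with $\gamma$. The face $f_0$ is on its left. By (\ref{sign}), using the side of $\gamma$ would decrease $\omega(P(x,y))$, which is absurd. \cq

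The path $P(x,y)$ does not depend on the choice of the flow. The unions $T^+_x=\bigcup_yP(x,y)$ and $T^-_x=\bigcup_yP(y,x)$ are spanning trees, which we root at $x$. In both of them the height of $v$ is $\ell(v)=d(x,v)$. Taking the mirror image of $m$, with the same root face, changes $\omega$ into $-\omega$ and exchanges $T^+_x$ and $T^-_x$.

We now fix $x$ and code $(m,x)$ by a plane tree $\tau(m,x)$, whose vertices we call {\it nodes}. The coding is a form of the slice decomposition of Bouttier and Guitter \cite{BG2}, which is closely related to blossom trees \cite{Sch,BDG}. We give the details because we need its relation to $T^+_x$.

An oriented edge $e$ from $a$ to $b$ is given the {\it type} $\ell(b)-\ell(a)\in\{-1,0,1\}$ and the {\it position} $X_e=1+(\ell(a)+\ell(b))/2$. The root node $\varnothing$ has a special type $*$, and its position is one plus the height of the origin of the root edge. Its children are the oriented edges having $f_0$ on their left, listed around $f_0$ from the root edge. The other nodes are obtained recursively:
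\begin{itemize}
\item A node $e$ which is an edge of $T^+_x$ has no child.
\item Otherwise, let $f$ be the face to the right of $e$. The children of $e$ are the $\deg f-1$ oriented edges having $f$ on their left, other than the reverse of $e$. They are listed so as to form a path from $a$ to $b$.
\end{itemize}
The edges outside $T^+_x$ are dual to a spanning tree of the dual graph, and the recursion explores this tree from $f_0$. Each edge outside $T^+_x$ therefore gives one node, and each edge of $T^+_x$ gives two.

A node $e$ outside $T^+_x$ cannot have type $1$. Indeed, $f_0$ lies to the left of the cycle that $e$ closes in $T^+_x$, so that $\omega(P(x,a))+\omega(e)<\omega(P(x,b))$ by (\ref{sign}). Hence $P(x,a)$ followed by $e$ is not a geodesic.

We call a node {\it fertile} if its type is $-1$ or $0$. We call it a {\it step} if it has type $1$, or has type $-1$ and no child. Then $\tau(m,x)$ has exactly $n$ fertile nodes. Its steps are the oriented edges of $T^+_x$, and in lexicographical order they follow the contour of $T^+_x$, started at some corner. Finally, $\tau(m,x)$ determines $(m,x)$: It lists the sides of each face, and the two sides of an edge of $T^+_x$ are recovered by matching the steps cyclically as parentheses.

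If the children of a node have types $(\alpha_1,\ldots,\alpha_N)$, the position of the $i$-th child minus that of its parent is
\begin{equation}\label{disp}
\Delta_i=\frac12\Big(\sum_{j<i}\alpha_j-\sum_{j>i}\alpha_j\Big).
\end{equation}

Let us introduce the corresponding Galton-Watson trees. The weight $\varpi$ of a word $(\alpha_1,\ldots,\alpha_N)$ is the product of a factor $R$ for each letter $-1$ and a factor $S$ for each letter $0$. Nodes of type $1$ have no child. The word formed by the children of any other node has the following law.
\begin{itemize}
\item Type $-1$: The empty word has probability $1/R$, and a word with sum $-1$ has probability $q_{N+1}\varpi/R$.
\item Type $0$, which occurs only if $S>0$: A word with sum $0$ has probability $q_{N+1}\varpi/S$.
\item Type $*$: A nonempty word with sum $0$ has probability $q_N\varpi/Z_*$, where $Z_*\in(0,\infty)$ is the normalizing constant.
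\end{itemize}
Positions are defined by (\ref{disp}). We write $\P_{\alpha,h}$ for the law of the tree whose root has type $\alpha$ and position $h$. A tree is {\it positive} if all its fertile nodes have position at least $1$. In the product of the above probabilities over $\tau(m,x)$, the factors $R$ and $S$ cancel and $\mu(m)/Z_*$ remains. We have thus proved the following lemma.

\begin{lemma}\label{transfer}
Let $A$ be a set of trees. The total weight of the maps $m$ with $n$ edges such that $\tau(m,x)\in A$ for some $x$ is at most
$$Z_*\sum_{h=1}^{n+1}\P_{*,h}(\tau\in A,\ \tau\hbox{ is positive and has $n$ fertile nodes}).$$
In particular, $Z_n\le Z_*(n+1)$.
\end{lemma}

\section{Estimates for spatial trees}

In this section the root has a fertile type $\alpha$. For a fertile node $u$, let $N_u$ be its number of children. Let $\xi_u$ be its number of children of type $1$, plus one if $u$ is itself a step. Then $|\tau|:=\sum_u\xi_u$ is the number of steps. We drop the index $u$ for the root. Sums over $u$ run over fertile nodes, and sums over $i$ run over the fertile children of the root.

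If $S>0$, the mean matrix of the two fertile types is irreducible and conjugate to the Jacobian matrix of Section 2. If $S=0$, this Jacobian matrix is scalar, and its diagonal entry is the mean number of fertile children. In both cases, there are numbers $\nu_\alpha>0$ such that
\begin{equation}\label{harm}
\E_{\alpha,h}\Big[\sum_i\nu_i\Big]=\nu_\alpha,
\end{equation}
where $\nu_i$ is the value of $\nu$ at the type of child $i$. We use three further facts.
\begin{description}
\item{(a)} $N$ has an exponential moment, also for type $*$, and $|\Delta_i|\le N$.
\item{(b)} Reversing the word of children preserves its law and changes the sign of the displacement of each child.
\item{(c)} The variable $\sum_i\nu_i$ is not constant. Each of the following events has positive probability: $\xi\ge1$; there are at least two fertile children; some fertile child has $\Delta_i\ne0$.
\end{description}
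Fact (a) follows from the bound $[z^\alpha](z+S+R/z)^N\le R^{-\alpha/2}(S+2\sqrt R)^N$, and (b) from (\ref{disp}). For (c), take $k\ge3$ with $q_k>0$ and use the following words of length $k-1$. For type $0$, use $(0,\ldots,0)$ and $(1,-1,0,\ldots,0)$. For type $-1$, use $(-1,0,\ldots,0)$ if $S>0$ and $(-1,\ldots,-1,1,\ldots,1)$ if $S=0$, together with the empty word. By (\ref{harm}) and (c), the tree is critical and nondegenerate, hence a.s.\ finite.

We will apply the following comparison principle. Let $G_u\ge0$ be a function of the type, the position and the word of children of $u$. If $\varphi\ge0$ is such that
\begin{equation}\label{super}
\E_{\alpha,h}\Big[G\prod_i\varphi(\alpha_i,h+\Delta_i)\Big]\le\varphi(\alpha,h)\qquad\hbox{for all }\alpha,h,
\end{equation}
then $\E_{\alpha,h}[\prod_uG_u]\le\varphi(\alpha,h)$. Indeed, induction on $k$ gives this bound for the expectation restricted to trees with no fertile node at generation $k$, and we let $k\to\infty$.

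\begin{lemma}\label{size}
There is $\theta_0\in(0,1)$ such that $\E_{\alpha,h}[e^{-\theta^4|\tau|}]\le1-c\theta^2$ for $0<\theta\le\theta_0$. Moreover, $\E_{\alpha,h}[\exp\sum_u(\lambda-\xi_u)]\le1$ if $\lambda>0$ is small enough.
\end{lemma}

\proof Put $Y=\theta^4\xi+\varepsilon\theta^2\sum_i\nu_i$. From $e^{-Y}\le1-Y+Y^2/2$, we get
$$\E[e^{-Y}]\le1-\varepsilon\theta^2\nu_\alpha-\theta^4\E[\xi]+C(\varepsilon^2\theta^4+\theta^8).$$
Since $\E[\xi]>0$, this is at most $\exp(-\varepsilon\theta^2\nu_\alpha)$ if $\varepsilon$ and $\theta_0$ are small. So (\ref{super}) holds with $G_u=e^{-\theta^4\xi_u}$ and $\varphi=\exp(-\varepsilon\theta^2\nu_\alpha)$. For the second assertion, take $G_u=e^{\lambda-\xi_u}$ and $\varphi=1$. \cq

The next bound is classical for a single type (see \cite{LS}). We prove it by the usual barrier method.

\begin{lemma}\label{arm}
For every $\rho>0$, $\P_{\alpha,0}(\max_u|X_u|\ge\rho)\le C\rho^{-2}$.
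\end{lemma}

\proof Let $A\ge1$ and $\psi(y)=A/(\sqrt A+y^+)^2$. For $y>0$ and $D=\sqrt A+y$, we have
$$\psi(y+\Delta)+\psi(y-\Delta)-2\psi(y)\le CA\,D^{-4}(\Delta^2+\Delta^4).$$
This follows from Taylor's formula and the bound $\psi(y\pm\Delta)\le A(D\pm\Delta)^{-2}$ if $|\Delta|\le D/2$, and from $\psi\le1$ otherwise. Set $Y=\sum_i\nu_i\psi(y-\Delta_i)$ and $Y_0=\psi(y)\sum_i\nu_i$. By convexity, then (a) and (b),
$$\E[e^{-Y}]\ge\E[e^{-Y_0}]-\E[e^{-Y_0}(Y-Y_0)]\ge\E[e^{-Y_0}]-CA^{-1}\psi(y)^2.$$
Since $\sum_i\nu_i$ has positive variance and $\psi\le1$, we also have $\E[e^{-Y_0}]\ge e^{-\nu_\alpha\psi(y)}+c\psi(y)^2$. We fix $A$ so large that $\E[e^{-Y}]\ge e^{-\nu_\alpha\psi(y)}$ for all $y>0$.

Stop each line of descent at its first fertile node with position at least $\rho$. The product of $\exp(-\nu_u\psi(\rho-X_u))$ over the fertile nodes that are stopped before generation $k$, or are present at generation $k$, is a bounded submartingale. Its limit is at most $e^{-\min\nu}$ if some node is stopped. Hence
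$$(1-e^{-\min\nu})\,\P_{\alpha,0}(\max_uX_u\ge\rho)\le\nu_\alpha\psi(\rho).$$
The minimum is handled by (b). \cq

We now use positivity. Fix $\delta=10^{-3}$ and define the cost of a fertile node of a positive tree by
$$\gamma_u=(1+N_u)\big(X_u^{-4}+\one_{\{N_u>\delta X_u\}}\big).$$

\begin{lemma}\label{hardy}
There is $\lambda>0$ such that $\E_{\alpha,h}[\exp(\lambda\sum_u\gamma_u)\,;\,\tau\hbox{ positive}]\le1$ for all $\alpha$ and $h$.
\end{lemma}

\proof Let $g(h)=h^{-2}$ for $h\ge1$, and $g(h)=1-2(h-1)+3(h-1)^2$ for $h<1$. This function is positive, and $g''(h)=6(h\vee1)^{-4}$. For $h\ge1$ and $\Delta\in\frac12\Z$, we have
$$g(h+\Delta)+g(h-\Delta)-2g(h)\ge c\,h^{-4}\,\one_{\{\Delta\ne0\}},\qquad g(h+\Delta)\le C(1+\Delta^4)\,h^{-2}.$$
The first bound reduces to $\Delta=1/2$ by convexity. For the second one, distinguish whether $|\Delta|\le h/2$ or not. Put $Y=\varepsilon\sum_i\nu_ig(h+\Delta_i)$. By (a), (b) and (c),
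$$\E[Y]\ge\varepsilon\nu_\alpha g(h)+c\,\varepsilon h^{-4},\qquad \E[Y^2]\le C\varepsilon^2h^{-4}.$$
We can thus fix $\varepsilon$ such that $\E[e^{-Y}]\le e^{-\varepsilon\nu_\alpha g(h)}-ch^{-4}$ for all $h\ge1$. On the other hand, the cost of the root satisfies $\gamma\le2(1+N)$ and $\gamma\le C(1+N)^5h^{-4}$. Hence $\E[e^{\lambda\gamma}-1]\le C\lambda h^{-4}$ for small $\lambda$, and then
$$\E[e^{\lambda\gamma}e^{-Y}]\le\E[e^{-Y}]+\E[e^{\lambda\gamma}-1]\le e^{-\varepsilon\nu_\alpha g(h)}.$$
This gives (\ref{super}) with $G_u=\one_{\{X_u\ge1\}}e^{\lambda\gamma_u}$ and $\varphi=e^{-\varepsilon\nu_\alpha g(h)}\le1$. \cq

We next count oscillations. By a {\it gauge} we mean either a positive constant function $\rho$ or the function $\rho(h)=\delta h$. Given a gauge and a positive tree, we mark the root. We then recursively mark a fertile node $u$ if $|X_u-X_w|>\rho(X_w)$, where $w$ is the most recent marked strict ancestor of $u$. Let $M_\rho$ be the number of marked nodes that have a marked strict descendant.

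\begin{lemma}\label{marks}
There are $\lambda,\Lambda>0$ such that, for every gauge and all $\alpha$ and $h$,
$$\E_{\alpha,h}\Big[\exp\Big(\lambda M_\rho-\Lambda\sum_u\frac{1+\xi_u}{\rho(X_u)^4}\Big)\,;\,\tau\hbox{ positive}\Big]\le1.$$
\end{lemma}

\proof Take $\lambda=\theta_0^4$. We restrict the expectation to trees with no fertile node at generation $k$, and argue by induction on $k$. We may assume that $h\ge1$. Call exit nodes the first fertile nodes on each line of descent such that $|X_u-h|>\rho(h)$. Let $\mathcal E$ be the event that there is one, and let $\mathcal D$ be the set of fertile nodes that are neither exit nodes nor descendants of exit nodes.

Given the tree truncated at the exit nodes, the subtrees of these nodes are independent Galton-Watson trees. This is the spatial Markov property, as in \cite[Section 5]{LG1}. Furthermore, $M_\rho$ is $\one_{\mathcal E}$ plus the sum of the values of $M_\rho$ for these subtrees. By induction each subtree contributes a factor at most $1$. Since $\rho(X_u)\le2\rho(h)$ on $\mathcal D$, it suffices to check that
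$$\E\Big[\exp\Big(\lambda\one_{\mathcal E}-\theta^4\sum_{u\in\mathcal D}(1+\xi_u)\Big)\Big]\le1,\qquad\hbox{where }\theta=\frac{\Lambda^{1/4}}{2\rho(h)}.$$
This is clear if $\theta>\theta_0$, because $\mathcal D$ contains the root. If $\theta\le\theta_0$, Lemmas \ref{size} and \ref{arm} bound the left-hand side by
$$\E[e^{-\theta^4|\tau|}]+e^\lambda\,\P(\mathcal E)\le1-c\sqrt\Lambda\,\rho(h)^{-2}+C\rho(h)^{-2},$$
which is at most $1$ if $\Lambda$ is large. \cq

Our last estimate says that a long displacement requires many steps on each side of the ancestral line. Let $\sigma^-(u)$, resp.\ $\sigma^+(u)$, be the number of steps that come before, resp.\ after, the subtree of $u$.

\begin{lemma}\label{side}
There is $\kappa>0$ such that, for $0<\theta\le\theta_0$, $k\ge0$ and either sign,
$$\E_{\alpha,0}\Big[\sum_{u\ \rm at\ generation\ \it k}\exp\big(\kappa\theta|X_u|-\theta^4\sigma^\pm(u)\big)\Big]\le C.$$
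\end{lemma}

\proof By (b), we may consider $\sigma^-$. Let $\chi_i=1$ if child $i$ is preceded by a fertile sibling, and $\chi_i=0$ otherwise. Let $\beta=\pm\kappa\theta$. If $\kappa$ is small, (a), (b) and (c) give
$$\E\Big[\sum_i\nu_ie^{\beta\Delta_i}(1-c\theta^2\chi_i)\Big]\le\nu_\alpha+C\kappa^2\theta^2-c\theta^2\,\E\Big[e^{-N}\sum_i\nu_i\chi_i\Big]\le\nu_\alpha,$$
where $c$ is the constant of Lemma \ref{size}. Decompose the tree at the first generation, and apply that lemma to the subtree of a preceding fertile sibling. By induction on $k$, the sum of $\nu_u\exp(\beta X_u-\theta^4\sigma^-(u))$ over generation $k$ has mean at most $\nu_\alpha$. We add the bounds for the two values of $\beta$. \cq

\section{Geometric properties of large maps}

Let $T$ be one of the trees $T^\pm_x$. For $j\ge1$ and $s=2^j$, set
$$A_j(T)=\{v: s\le\ell(v)\le8s,\ v\hbox{ has a descendant at height }\ell(v)+s\}.$$
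This set contains the parent of each of its vertices of height greater than $s$. Let $b_j(T)$ be the number of its leaves, meaning its elements with no child in $A_j(T)$. No such leaf is an ancestor of another one. The sum of the $b_j(T)$ is a variant of the integrated skeleton dimension of \cite{KV}.

\begin{proposition}\label{geom}
Let $p>0$. For $n$ large, all maps with $n$ edges outside a set of weight at most $n^{-p}$ have the following properties, for all $x,y\in V$.
\begin{description}
\item{\rm(G1)} $\sum_{v\in V}(1+d(x,v))^{-4}\le C\log n$.
\item{\rm(G2)} $\sum_{j\ge1}b_j(T^\pm_x)\le C\log n$.
\item{\rm(G3)} $|V|\ge cn$. If $\log^2n\le r\le n^{1/5}$, then $V$ is the union of at most $Cnr^{-4}$ sets of diameter at most $r$.
\item{\rm(G4)} If $v\in I(x,y)$ and $d(v,y)=s\ge1$, then $v\in I(x,y')$ for at least $cs^4/\log^3n$ vertices $y'\in B(v,s)$.
\item{\rm(G5)} $|I(x,y)|\le C(1+d(x,y))\log^2n$.
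\end{description}
\end{proposition}

\proof {\it First step.} We apply the estimates of Section 4 to the subtrees of the fertile children of $\varnothing$, which are independent given the first generation. Marks are placed in each of these subtrees, and $M_\rho$ now denotes the total. By Markov's inequality and Lemma \ref{transfer}, outside a set of weight at most $n^{-p-2}$, every tree $\tau(m,x)$ satisfies
\begin{gather}
N_\varnothing\vee\max_uN_u\le C\log n,\qquad \sum_u\gamma_u\le C\log n,\qquad n\le C|V|+C\log n,\label{e1}\\
M_\rho\le C\sum_u(1+\xi_u)\,\rho(X_u)^{-4}+C\log n,\label{e2}\\
\kappa\theta\,|X_u-X_w|\le\theta^4\sigma^\pm_w(u)+C\log n.\label{e3}
\end{gather}
In (\ref{e2}), $\rho$ is the gauge $\delta h$ or a constant in $\{1,\ldots,n\}$. In (\ref{e3}), $\theta=\theta_02^{-i}$ with $0\le i\le n$, $u$ is a fertile node in the subtree of the fertile node $w$, and $\sigma^\pm_w$ is computed in that subtree. For (\ref{e3}) and for the bound on $N_u$, we have taken a union bound over the fertile nodes of the first $n$ generations, whose expected number is $O(n)$ by (\ref{harm}).

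Each vertex $v\ne x$ is the endpoint of exactly one step of type $1$, whose position is $\ell(v)+1/2$. If $N_u\le\delta X_u$, the children of $u$ have positions at least $X_u/2$. The sum in (G1) is therefore at most $1+N_\varnothing+16\sum_u\gamma_u$. So (\ref{e1}) gives (G1), as well as $|V|\ge cn$.

\smallskip
\noindent{\it Second step.} Fix a gauge $\rho$, and call a fertile node $u$ large if $N_u>\rho(X_u)$. We call {\it anchors} the children of $\varnothing$, the children of large nodes, and the nodes counted by $M_\rho$. Let $a_\rho$ be their number. Say that two nodes are close if their positions $h,h'$ satisfy $|h-h'|\le\rho(h)\vee\rho(h')$.

Let $z$ be a step and $w$ the last anchor on its ancestral line. We claim that $w$ and $z$ are linked by a chain of at most five close pairs. We may assume that $w\ne z$. No node of the path from $w$ to the parent of $z$ is large, and at most one node $w''$ strictly between $w$ and $z$ is marked. Let $w'$ be the last marked node on the ancestral line of $w$, possibly $w$ itself. The chain is
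$$w,\quad w',\quad \hbox{parent of }w'',\quad w'',\quad \hbox{parent of }z,\quad z,$$
where the two middle terms are omitted if $w''$ does not exist.

The steps descending from an anchor are consecutive. The contour of $T^+_x$ is thus divided by at most $2a_\rho$ cuts into blocks on which the last anchor does not change. On each block, the oscillation of $X$ is at most $10\rho$ for a constant gauge, and the oscillation of $\log X$ is at most $20\delta$ for the gauge $\delta h$.

Take first the constant gauge $\rho=\lfloor r/50\rfloor$, with $r$ as in (G3). No node is large and $\sum_u(1+\xi_u)\le3n$, so that $a_\rho\le Cnr^{-4}$ by (\ref{e2}). The heights visited by a block vary by at most $10\rho+1$. The vertices it visits are then within distance $20\rho+2\le r$ of each other in $T^+_x$. This proves (G3).

Take now $\rho(h)=\delta h$. Then $a_\rho\le C\log n$ by (\ref{e1}) and (\ref{e2}). If $v$ has a descendant at height $\ell(v)+s$, call {\it ascent} from $v$ the part of the contour that explores the subtree of $v$ until it first reaches this height. Its first and last steps have positions $\ell(v)+3/2$ and $\ell(v)+s+1/2$. If $s=2^j\ge2$ and $v\in A_j(T^+_x)$, the ratio of these positions is at least $19/18>e^{20\delta}$. Hence the ascent contains a cut, at a height in $[s,9s]$. The ascents from the leaves of $A_j(T^+_x)$ are disjoint, and a given height lies in $[2^j,9\cdot2^j]$ for at most four values of $j$. Thus $\sum_jb_j(T^+_x)\le8a_\rho$. We get the same bound for $T^-_x$ by also discarding the mirror images of the exceptional maps. This proves (G2).

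\smallskip
\noindent{\it Third step.} Consider an ascent from $v$ to height $\ell(v)+s$, for any $s\ge1$, and let $k$ be its number of steps. We claim that
\begin{equation}\label{asc}
k\ge cs^4/\log^3n.
\end{equation}
Since $k\ge s$, we may assume that $s/\log n$ is larger than any given constant. Let $z$ and $z'$ be the first and the last step. Consider their most recent common ancestor if $z$ precedes $z'$ in lexicographical order, and $\varnothing$ otherwise. Let $w$ and $w'$ be the children of this node whose subtrees contain $z$ and $z'$. The ascent contains all steps after $z$ in the subtree of $w$, and all steps before $z'$ in the subtree of $w'$. We apply (\ref{e3}) to $w$ and the parent of $z$, unless $z=w$, and similarly to $w'$ and the parent of $z'$. With the bound on the numbers of children, we get
$$s-1=X_{z'}-X_z\le C_1(\theta^3k+\theta^{-1}\log n)$$
for a constant $C_1$. Choosing $\theta$ between $8C_1s^{-1}\log n$ and twice this value gives (\ref{asc}). It follows that $v$ has at least $k/2\ge cs^4/\log^3n$ descendants in $T^+_x$ within distance $s$.

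The weight of a map does not depend on its root. At the price of multiplying the exceptional weight by $2n$, the last conclusion holds for every choice of the root edge. Let $x,v,y$ be as in (G4). If $v\ne x$, re-root the map at the edge by which some geodesic from $x$ to $y$ enters $v$. By Lemma \ref{extremal}, $y$ is then a descendant of $v$ in $T^+_x$, and this is also true if $v=x$. Every descendant $y'$ of $v$ satisfies $v\in I(x,y')$, so (G4) follows.

\smallskip
\noindent{\it Fourth step.} Fix $k\ge3$ with $q_k>0$. For $0\le t\le d(x,y)-k+1$, call {\it $t$-arc} the portion between times $t$ and $t+k-1$ of a geodesic from $x$ to $y$. Let $J=J(m,x,y,t)$ be the maximal number of vertex-disjoint $t$-arcs.

\begin{lemma}\label{surgery}
Summing over all maps with $n$ edges and all $x,y,t$ as above,
$$\sum\mu(m)\,\big((1+q_k^2)^J-1\big)\le Cn^5.$$
\end{lemma}

Let us admit the lemma for a moment. Outside a set of weight at most $n^{-p-1}$, we then have $J\le C\log n$ for all $x,y,t$. Every $t$-arc meets one of the arcs of a maximal family, and a ball of radius $2k$ has at most $C\log n$ vertices by (G1). So the $t$-arcs cover at most $C\log^2n$ vertices. Summing over $t$ gives (G5) when $d(x,y)\ge k-1$. For smaller distances, (G5) follows from (G1). \cq

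\noindent{\bf Proof of Lemma \ref{surgery}:} Take a nonempty family of $j$ disjoint $t$-arcs. Cut the map open along each of them, and divide the resulting hole into two faces of degree $k$ by a {\it diagonal} joining the two ends of the arc. The root is kept on the boundary of the old root face. We obtain a map $m'$ with $n+jk$ edges and weight $\mu(m)q_k^{2j}$.

We claim that the diagonals are exactly the $(t+1)$-th edges of the geodesics from $x$ to $y$ in $m'$. Let $\ell$ be the distance from $x$ in $m$, which both copies of a duplicated vertex inherit. Define
$$\ell'=\min(\ell,t)+(\ell-t-k+2)^+.$$
This function varies by at most $1$ along every edge of $m'$. Each diagonal is the $(t+1)$-th edge of a path of length $\ell'(y)$ from $x$ to $y$. Such a path is therefore a geodesic, and $\ell'$ increases by $1$ along each edge of any geodesic from $x$ to $y$. At time $t$, such a geodesic is at a vertex with $\ell=t$, because either $t=0$ or the preceding vertex has $\ell=t-1$. At time $t+1$, it is at a vertex with $\ell=t+k-1\ge t+2$. It has thus used a diagonal, which proves the claim.

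Consequently $(m',x,y,t)$ determines the diagonals, and then $m$ and the family of arcs. We sum over the nonempty subfamilies of one maximal family. The sum in the lemma is then at most
$$(n+1)\sum_{n'\le n+k(n+1)}(n'+1)^2Z_{n'},$$
and we conclude by Lemma \ref{transfer}. \cq

\section{Proof of the main results}

We fix a map that satisfies (G1)--(G5). By (G1), we have
\begin{equation}\label{vol}
|B(x,r)|\le Cr^4\log n\qquad\hbox{for all }x\in V,\ r\ge1.
\end{equation}

\noindent{\bf Proof of Theorem \ref{highway}:} Let $v\in W_s$ be the midpoint of a geodesic from $x$ to $y$ of length $2s$. Property (G4) provides $cs^4/\log^3n$ vertices $y'\in B(v,s)$ such that $v\in I(y',x)$. For each of them, a second application of (G4) provides $cs^4/\log^3n$ vertices $x'\in B(v,s)$ such that $v\in I(y',x')$. Hence $v$ belongs to $I(x',y')$ for at least $cs^8/\log^6n$ pairs $(x',y')\in B(v,s)^2$.

On the other hand, (G5) and (\ref{vol}) show that, for every $x'$,
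$$\sum_{y'\in B(x',2s)}|I(x',y')|\le Cs^5\log^3n.$$
Summing over $x'\in V$ proves (i). Summing over $x'\in B(z,2s)$ gives, for every vertex $z$,
\begin{equation}\label{local}
|W_s\cap B(z,s)|\le Cs\log^{10}n.
\end{equation}

We turn to (ii). We take $H_r=V$ if $r<24$, and $H_r=\varnothing$ if there is no geodesic of length $r$. Otherwise, set $s=\lfloor r/3\rfloor$, and let $\mathcal Z$ be a maximal set of vertices at mutual distances greater than $s/4$. For $z\in\mathcal Z$, (\ref{local}) allows us to choose an integer $\rho_z\in[s/4,s/2]$ such that the set
$$H(z)=\{v\in W_s:d(z,v)=\rho_z\}$$
has at most $C\log^{10}n$ elements. Let $H_r$ be the union of these sets.

Between times $s$ and $2s$, a geodesic of length $r$ stays in $W_s$. At time $s$ it is within distance $s/4$ of some $z\in\mathcal Z$. At time $2s$ it is at distance at least $3s/4$ from $z$. It therefore meets $H(z)$.

Finally, the balls $B(z,\lfloor s/8\rfloor)$, $z\in\mathcal Z$, are disjoint. Since the diameter is at least $r$, each of them has at least $cs^4/\log^3n$ vertices, by (G4) with $x=v=z$. By (\ref{vol}), at most $CK^4\log^4n$ points of $\mathcal Z$ lie in $B(x,(K+1)r)$. Only these points contribute to $H_r\cap B(x,Kr)$, and (ii) follows. \cq

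\noindent{\bf Proof of Theorem \ref{hubs} (i):} We adapt the construction of \cite{KV}, where an iterated logarithm appears in the same way. Let $\pi_j(v)$, $j\ge1$, $v\in V$, be independent and uniform on $[0,1]$. If $d(x,y)\ge8$, define $s=2^j$ by $4s\le d(x,y)<8s$. The {\it window} of $(x,y)$ consists of the vertices of $P(x,y)$ at distance at least $s$ from both ends. It has at least $2s+1$ vertices. It is a portion of an ancestral line in $A_j(T^+_x)$, and also in $A_j(T^-_y)$. Let $\eta(x,y)$ be the vertex of the window that minimizes $\pi_j$. Then
$$\cL(x)=B(x,7)\cup\{\eta(x,y),\,\eta(y,x):d(x,y)\ge8\}$$
defines a hub labeling, and $|B(x,7)|\le C\log n$.

Fix $T=T^\pm_x$ and $j$. A hub contributed by a window in $A_j(T)$ is an endpoint, and the minimizer of $\pi_j$, of an ancestral path with $s+1$ vertices in $A_j(T)$. There are at most $|A_j(T)|\le8s\,b_j(T)$ such paths. For each of them, the minimum is attained at an endpoint with probability $2/(s+1)$. Summing over $j$ and using (G2), we obtain
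\begin{equation}\label{mean}
\E[|\cL(x)|]\le C\log n\qquad\hbox{for every }x.
\end{equation}

To bound the maximum, note that with probability $1-O(n^{-4})$ all hubs $\eta(x,y)$ satisfy $\pi_j\le3s^{-1}\log n$. Cut $A_j(T)$ between each branching vertex and its children. This leaves at most $2b_j(T)$ paths, each of which we cut into at most eight {\it segments} with at most $s$ vertices. A window is longer than a segment. If they meet, their intersection is therefore a subpath containing an end of the segment. So each hub is a lower record of $\pi_j$ on its segment, when the segment is read in one of the two directions.

Fix a direction, and let $Q$ be the number of records of a segment with value at most $3s^{-1}\log n$. If exactly $k$ vertices of the segment have such a value, the conditional mean of $2^Q$ is $\prod_{i=1}^k(1+1/i)=k+1$. Hence $\E[2^Q]\le1+3\log n$. For a fixed tree and direction, the variables $Q$ associated with all $j$ and all segments are independent, and there are at most $C\log n$ of them by (G2). By Markov's inequality, their sum exceeds $C\log n\,\log\log n$ with probability at most $n^{-2}$.

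A union bound shows that the required bound on $\max_x|\cL(x)|$ holds with probability tending to $1$. By (\ref{mean}), the required bound on the average over $U$ holds with probability at least $1/2$. Some choice of the $\pi_j$ satisfies both. \cq

\noindent{\bf Proof of Theorem \ref{hubs} (ii):} Let $\mathcal R$ be the set of powers of $2$ in $[\log^2n,n^{1/6}]$, so that $|\mathcal R|\ge c\log n$. By (G1), the sum of $r^{-4}|B(x,r)|$ over all $r=2^j$, $j\ge0$, is at most $C\log n$. We can thus fix a constant $A$ such that, for each $x$, the inequality $|B(x,r)|>Ar^4$ holds for at most $|\mathcal R|/8$ of these values. By (G3), we can fix a constant $\varepsilon>0$ such that, for $\log^2n\le r\le n^{1/5}$, at most $|V|/4$ vertices satisfy $|B(x,r)|<\varepsilon r^4$. Let $K\ge2$ be a power of $2$ with $\varepsilon K^4\ge2A$.

For $r\in\mathcal R$, let $V_r$ be the set of vertices $x$ such that
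$$|B(x,r)|\le Ar^4,\qquad |B(x,Kr)|\ge2Ar^4,\qquad |B(x,2Kr)|\le A(2Kr)^4.$$
Our choices ensure that $\sum_{r\in\mathcal R}|V_r|\ge|V||\mathcal R|/2$ for $n$ large.

Given a hub labeling, let $D_r$ be the set of vertices that have a hub at a distance in $(r/2,Kr]$. If $r<d(x,y)\le Kr$, then $x$ or $y$ belongs to $D_r$. Hence each $x\in V_r\setminus D_r$ has at least $Ar^4$ vertices of $D_r$ within distance $Kr$. Conversely, a ball of radius $Kr$ that contains a point of $V_r$ has at most $A(2Kr)^4$ vertices. Counting pairs, we get $|V_r\setminus D_r|\le(2K)^4|D_r|$. It follows that $\sum_{r\in\mathcal R}|D_r|\ge c|V|\log n$. A given hub of a given vertex is counted for at most $\log_2(2K)$ values of $r$, and the result follows. \cq

\noindent{\bf Proof of Corollary \ref{coro}:} We apply the theorems with a larger value of $p$ and divide the exceptional weight by $Z_n$. For (i), the set $H_{\lfloor r\rfloor+1}\cap B(x,4r)$ meets all geodesics of length greater than $r$ in $B(x,4r)$. For (ii), take $U=V$ and let the label of $x$ list the names of its hubs and their distances to $x$. The decoder minimizes $d(x,z)+d(z,y)$ over the common hubs $z$.

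For (iii), let $r\le n$ be a power of $2$. Color $H_r$ greedily with $O(\log^{14}n)$ colors, so that points of the same color are at distance greater than $4r$. For each color, the corresponding balls $B(z,2r)$ are disjoint. Take a tree of geodesics from the center in each of them, and extend this forest to a spanning tree. If $r\le d(x,y)<2r$, a geodesic from $x$ to $y$ meets some $z\in H_r$. The tree associated with the color of $z$ then realizes $d(x,y)$. \cq

\section{An application to maximal planar graphs}

The maps considered so far may have loops and multiple edges. We now treat simple triangulations, which are the embeddings of maximal planar graphs. Since our exceptional sets have weight $n^{-p}$ for any $p$, we can use the classical decomposition of a triangulation around its simple core. Such decompositions are used for the diameter in \cite{CFGN}.

\begin{theorem}\label{simple}
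Let $p>0$. There is a constant $C$ such that, for $k$ large, a uniform rooted simple triangulation with $n=3k$ edges satisfies the conclusions of Theorem \ref{highway} and of Theorem \ref{hubs} {\rm(i)} with probability at least $1-n^{-p}$. The conclusions of Corollary \ref{coro} then hold as well.
\end{theorem}

\proof We need two enumerative facts. The number of rooted simple triangulations with $3k$ edges is asymptotic to a constant times $k^{-5/2}(256/27)^k$ \cite{Tu1}. Next, let $t_j$ be the number of triangulations of the $2$-gon with $j$ inner vertices, where loops and multiple edges are allowed and a single edge accounts for $t_0=1$. Then $t_j(12\sqrt3)^{-j}=O(j^{-5/2})$, and $\sum_jt_j(12\sqrt3)^{-j}=3\sqrt3/4$ (see \cite[Section 2]{CLG}). Such a triangulation has $2j$ inner faces, and $q_3^2=(12\sqrt3)^{-1}$ for the weight $q_3$ of Section 2.

Given a simple triangulation $m_0$ with $3k$ edges, replace each edge by a triangulation of the $2$-gon, keeping the root on the boundary of the old root face. The resulting map $m$ determines $m_0$ and the inserted pieces. Indeed, every cycle of length at most $2$ lies in one piece, so the faces of $m_0$ are those that no such cycle separates from the root face. The total weight of the maps obtained from $m_0$ is
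$$q_3^{2k}\,(3\sqrt3/4)^{3k}=(27/256)^k.$$
Since $\sum_jj\,t_j(12\sqrt3)^{-j}<\infty$, at least half of this weight comes from maps with at most $Ck$ edges.

A geodesic of $m$ between two vertices of $m_0$ visits no inner vertex of a piece, so that distances in $m_0$ and in $m$ agree. If $m$ has at most $Ck$ edges and satisfies the conclusions of Theorems \ref{highway} and \ref{hubs} (i), then so does $m_0$, with a larger constant. It suffices to intersect the sets $H_r$ and $\cL(x)$ with the vertex set of $m_0$.

Apply the theorems with $p+4$ instead of $p$, and let $B_k$ be the number of maps $m_0$ for which the conclusions fail. Then
$$\frac12\,B_k\,(27/256)^k\le\sum_{3k\le n'\le Ck}(n')^{-p-4}.$$
The proportion of such maps is therefore $O(k^{-p-1/2})$. \cq

We end with a few comments. The power $r^{-3}$ in Theorem \ref{highway} (i) is optimal. Indeed, for $r\le n^{1/5}$, (\ref{vol}) and (G3) provide $cn/(r^4\log n)$ vertices at mutual distances greater than $4r$. Each of them starts a geodesic of length $3r$, and the middle thirds of these geodesics are disjoint subsets of $W_r$. Thus $|W_r|\ge cnr^{-3}/\log n$.

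The powers of the logarithm in Theorem \ref{highway} are unlikely to be optimal, and we expect the highway dimension to be of order $\log n$. We do not know whether the factor $\log\log n$ in Theorem \ref{hubs} is needed. Our lower bound concerns hub labelings only, and it does not show that arbitrary distance labels need $\log^2n$ bits. Finally, our method does not cover uniform planar graphs. The edges of their $3$-connected core have random lengths, and the coding of Section 3 relies on all lengths being equal.

\end{document}
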